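# Partial regularity of Lipschitz interfaces in two-phase Navier–Stokes flow with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a partial regularity theorem for the interface between two viscous incompressible fluids with surface tension, in dimension $n=2,3$. The fluids have the same density and arbitrary viscosities, and the interface is assumed to be locally a Lipschitz graph, of any slope. For suitable weak solutions, the interface is $C^{1,\alpha}$ outside a closed set. This set has zero area at every time, and zero $(n-2)$-dimensional measure at almost every time. The result applies in particular at the first singular time of a smooth solution. The proof is a blow-up argument in cylinders that move with the fluid. It leads to a fractional heat equation whose forcing is smooth in space but only square integrable in time.

## 1. Introduction

Two immiscible fluids with common density $\rho>0$ and viscosities $\mu^\pm>0$, separated by an interface $\Gamma_t$ with surface tension $\sigma>0$, obey
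$$
\rho(\partial_tu+u\cdot\nabla u)-\operatorname{div}(2\mu\,\mathbb Du)+\nabla p=\sigma\vec H\,\mathcal H^{n-1}\llcorner\Gamma_t,\qquad \operatorname{div}u=0. \tag{1.1}
$$
Here $\mathbb Du$ is the symmetric gradient, $\mu=\mu^\pm$ on the two sides of $\Gamma_t$, and $\vec H$ is the mean curvature vector. The interface is transported by $u$.

Away from the interface, the Caffarelli–Kohn–Nirenberg theorem [3] bounds the singular set of a suitable weak solution. Our purpose is to prove a theorem of the same kind for the interface. The heuristic is as follows. The scaling $(x,t)\mapsto(rx,rt)$ preserves the balance between viscosity and capillarity, and multiplies $\rho$ by $r$. At small scales, the height $h$ of a nearly flat interface should therefore solve
$$
\partial_th+\frac{\sigma}{2(\mu^++\mu^-)}(-\Delta)^{1/2}h=F, \tag{1.2}
$$
where $F$ accounts for the distant fluid. This forcing is smooth in space, but the energy only places it in $L^2$ in time. That is enough for a Hölder estimate on $\nabla h$.

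We work in a box $\Omega=B'\times J\subset\mathbb R^{n-1}\times\mathbb R$, in which $\Gamma_t=\{x_n=f(x',t)\}$, and we write $\Gamma=\{(x,t):0<t\le t_*,\ x\in\Gamma_t\}$. Suitable weak solutions are defined in Section 2.2.

**Theorem 1.1.** *Let $n\in\{2,3\}$ and $\alpha\in(0,1/2)$. Let $(u,p,f)$ be a suitable weak solution of (1.1) in $\Omega\times(0,t_*)$ with $|\nabla f|\le L$, for some $L<\infty$. There is a relatively closed set $\Sigma\subset\Gamma$ with the following properties.*

1. *Each point of $\Gamma\setminus\Sigma$ has a neighborhood in which $\nabla f$ is Hölder continuous in $(x',t)$ and uniformly $C^\alpha$ in $x'$. For $(x,t)\in\Gamma$ in this neighborhood and all small $r$,*
$$\min_{c\in\mathbb R^n}\int_{B_r(x)}|u(y,t)-c|^2\,dy\le Cr^{n-1+2\alpha}.$$
2. *The time slices of $\Sigma$ satisfy*
$$\mathcal H^{n-1}(\Sigma_t)=0\ \text{ for every }t\in(0,t_*],\qquad \mathcal H^{n-2}(\Sigma_t)=0\ \text{ for almost every }t.$$

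We call a point of $\Gamma$ *regular* if it has a neighborhood as in (1). In the plane, all points are regular at almost every time. In three dimensions, the singular set has zero length at almost every time. The final time $t_*$ is included, which gives Corollary 7.1 on the blow-up of smooth solutions.

No smallness is required of the slope, the velocity or the viscosity contrast. The Lipschitz bound is scale invariant, and some geometric hypothesis is necessary, because small droplets need not disappear (Remark 7.2). The theorem is conditional on this bound: we do not prove that the flow preserves it. We also do not treat unequal densities, or regularity beyond $C^{1,\alpha}$.

### 1.1. Literature overview

**Strong solutions.** Local solvability of (1.1) is due to Denisova [5]. Prüss and Simonett [15] showed that strong solutions become analytic at once. Köhne, Prüss and Wilke [11] proved convergence to equilibrium for solutions that develop no singularities. For planar Stokes flow, Matioc and Prokert [13] proved well-posedness and smoothing for graphs in $H^s$, $s>3/2$, using that the linearized operator is of order one. These results start from interfaces that are already better than $C^1$.

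**Weak solutions.** Global varifold solutions were constructed by Plotnikov [14], for non-Newtonian fluids in the plane, and by Abels [1]. Fischer and Hensel [7] proved that varifold solutions agree with the strong solution for as long as the latter exists. We know of no earlier partial regularity theorem for the interface in the evolution problem (1.1), even in the plane or for equal viscosities.

**Partial regularity and blow-up arguments.** The models for Theorem 1.1 are [3, 12] for a single fluid, and the theorems of Brakke [2] and Kasai–Tonegawa [10] for mean curvature flow. We combine a Caccioppoli inequality with a blow-up argument in the manner of Evans [6]. Our local form of the surface energy is the relative entropy of [7], with a constant reference normal. Cylinders following a mollified flow come from Vasseur [16], and a covering theory for them was developed by Yang [17]. Blowing up a flat front to a fractional heat equation, in order to gain spatial regularity despite rough dependence on time, was used for the Hele-Shaw problem by Chang-Lara and Guillen [4]. Their proof relies on a comparison principle, which (1.1) lacks.

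### 1.2. Overview of the method

We measure the solution by a scale invariant excess $E$, made of the dissipation, the kinetic energy, the tilt of the interface and the pressure.

**Caccioppoli inequality.** In Section 3 we bound the excess by two weaker quantities: the $L^2$ oscillation of the velocity, and the $L^2$ distance of the interface from a plane.

**Excess decay.** In Section 4 we show that a small excess decays like $r^{2\alpha}$. We then show that the excess becomes small wherever the dissipation is small at all small scales.

**Limiting equations.** The decay of the two weaker quantities is proved in Section 5. The heights converge strongly to a solution of (1.2). The velocities need not converge strongly, since they can oscillate on the much shorter viscous time scale. We estimate them on each viscous time window separately and add the results.

**Covering.** In Section 6 we count the moving cylinders that carry a definite amount of dissipation.

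## 2. Preliminaries

### 2.1. Notation

We write $x=(x',x_n)$, and $B'_r$ for balls in $\mathbb R^{n-1}$. Set $M=4(L+1)$ and $\mathsf C_r=B'_r\times(-Mr,Mr)$. The upward unit normal to $\Gamma_t$ is $\nu$. The map $A(\zeta)=\zeta/\sqrt{1+|\zeta|^2}$ is strongly monotone on bounded sets.

Constants depend only on $n,L,\sigma,\mu^\pm,\alpha$, unless a subscript indicates otherwise. They do not depend on $\rho$. We use the embeddings $H^1\subset L^6$ and $H^{3/4}\subset L^4$, valid for $n\le3$, and the boundedness of the trace from $H^{3/4}$ to $L^2$ of a Lipschitz graph.

### 2.2. Suitable weak solutions

**Definition 2.1.** Let $f:B'\times[0,t_*]\to J$ be continuous, with values in a compact subinterval of $J$ and $|\nabla f|\le L$. Let
$$u\in L^\infty_tL^2_x\cap L^2_tH^1_x,\qquad \operatorname{div}u=0,\qquad p\in L^2_tH^{-1}_x .$$
We call $(u,p,f)$ a *suitable weak solution* if three conditions hold. First, in the sense of traces,
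$$\partial_tf=u\cdot(-\nabla f,1)\quad\text{on }\Gamma_t. \tag{2.1}$$
Second, for every $X\in C^\infty_c(\Omega\times(0,t_*);\mathbb R^n)$,
$$\int\Big[\int_\Omega\big((2\mu\mathbb Du-\rho u\otimes u):\nabla X-\rho u\cdot\partial_tX\big)-\langle p,\operatorname{div}X\rangle+\sigma\int_{\Gamma_t}\operatorname{div}_\Gamma X\Big]dt=0. \tag{2.2}$$
Third, for every smooth $\varphi\ge0$ with compact support in $x$, in the sense of distributions in $t$,
$$
\begin{aligned}
\frac d{dt}\Big(\int\frac\rho2|u|^2\varphi+\sigma\int_{\Gamma_t}\varphi\Big)+\int2\mu|\mathbb Du|^2\varphi
\le{}&\int\frac\rho2|u|^2(\partial_t\varphi+u\cdot\nabla\varphi)-\int2\mu(\mathbb Du\,u)\cdot\nabla\varphi\\
&+\langle p,u\cdot\nabla\varphi\rangle+\sigma\int_{\Gamma_t}\big(\partial_t\varphi+(u\cdot\nu)(\nu\cdot\nabla\varphi)\big).
\end{aligned}\tag{2.3}
$$

Smooth solutions satisfy (2.3) with equality. By (2.2), $u$ has a weakly continuous representative in $L^2$, which we always use.

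The definition has two invariances. The triple $u(rx,rt)$, $rp(rx,rt)$, $f(rx',rt)/r$ is a solution with density $\rho r$. Also, for a path $z\in H^2$, the triple
$$u(x+z,t)-\dot z,\qquad p(x+z,t)+\rho\ddot z\cdot x,\qquad f(x'+z',t)-z_n$$
is a solution. To check (2.3) for the latter, subtract from (2.3) the momentum equation tested with $\varphi\dot z$, and add the identity for $\frac d{dt}\int\frac\rho2|\dot z|^2\varphi$.

### 2.3. Moving cylinders

Fix $\xi\in C_c^\infty(\mathsf C_{1/2})$ with $0\le\xi\le1$ and $\xi=1$ on $\mathsf C_{1/4}$. An *$r$-path* is a solution of
$$\dot z(t)=\Big(\int\xi^2\Big)^{-1}\int\xi^2(y)\,u(z(t)+ry,t)\,dy .$$
The vector field on the right is smooth in space and divergence free, so its flow preserves volume. By (2.2), $z\in H^2$. For $r\le1$, Hölder's inequality gives
$$|\dot z|\le Cr^{-1/2}\|u(t)\|_{L^6(z+\mathsf C_r)}. \tag{2.4}$$
Let $z$ be the $r$-path with $z(t_0)=x_0$, and set
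$$I_r(t_0)=(t_0-r,t_0+r)\cap(0,t_*],\qquad Q_r(x_0,t_0)=\{(x,t):t\in I_r(t_0),\ x\in z(t)+\mathsf C_r\}.$$
By (2.4), the displacement of $z$ during $I_r(t_0)$ tends to zero with $r$, uniformly. Hence these cylinders are defined for all small $r$, locally uniformly in the center.

The two invariances turn $Q_r(x_0,t_0)$ into $\mathsf C_1\times I$, where $I$ has endpoints $-1$ and some $\tau\in[0,1]$. The density becomes $\varrho=\rho r$, and the new velocity $v$ satisfies
$$\int\xi^2v\,dx=0\quad\text{at each time}. \tag{2.5}$$
We call this the *normal form*, and we keep the letters $p,f$. In normal form, define
$$
\begin{aligned}
D&=\int_I\int_{\mathsf C_1}|\nabla v|^2, & K&=\operatorname*{ess\,sup}_I\,\varrho\min_c\int_{\mathsf C_1}|v-c|^2+\min_a\,\sup_I\int_{B_1'}|\nabla f-a|^2,\\
U&=\int_I\min_c\int_{\mathsf C_1}|v-c|^2, & P&=\int_I\min_{\ell\text{ affine}}\|p-\ell\|^2_{H^{-1}(\mathsf C_1)},\\
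T&=\min_a\int_I\int_{B_1'}|\nabla f-a|^2, & Z&=\min_{|a|\le L+1}\int_I\min_b\int_{B_1'}|f-a\cdot x'-b|^2 .
\end{aligned}
$$
The *excess* is $E=D+K+P$. The optimal slopes in $K$ and $T$ satisfy $|a|\le L$. The supremum of the tilt in $K$ equals its essential supremum, by weak lower semicontinuity. By (2.5) and Poincaré's inequality,
$$T\le2K,\qquad Z\le CT,\qquad \iint|v|^2\le CU\le CD,\qquad \operatorname*{ess\,sup}_I\varrho\int|v|^2\le CK. \tag{2.6}$$

We write $D(r;x_0,t_0)$ to display the cylinder, so that $D(r;x_0,t_0)=r^{1-n}\iint_{Q_r(x_0,t_0)}|\nabla u|^2$. In normal form, $D(s)$ refers to the cylinder of radius $s$ with the same center. The same conventions apply to the other quantities. All of them are insensitive to adding a function of time to $v$ or $f$, or an affine function of $x$ to $p$. Thus, if a cylinder of radius $sr$ lies in one of radius $r$, each quantity for the former is at most $C_s$ times the same quantity for the latter.

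**Lemma 2.2.** *There is $\delta_0>0$ such that the following holds for a cylinder in normal form with $D\le\delta_0$.*

(a) *Let $s\le1/4$, and let $y$ be an $s$-path with $y(t_1)\in\mathsf C_{1/4}$ for some $t_1\in I$. Then $|y(t)-y(t_1)|\le CD^{1/2}\le1/32$ for $t\in I$ with $|t-t_1|\le s$. In particular,*
$$Q_s(x_1,t_1)\subset\mathsf C_{1/4}\times I\qquad\text{if }s\le\tfrac1{16},\ x_1\in\mathsf C_{1/8},\ t_1\in I,\ |t_1|<\tfrac14 .$$

(b) *If the center lies on $\Gamma$, then on $B_1'\times I$,*
$$\|\partial_tf\|_{L^2}\le CD^{1/2},\qquad |f(x',t)-f(x',0)|\le CD^{1/4}\le\tfrac18 .$$
*If moreover $K\le1$ and $a$ is optimal for $K$, then $|f-a\cdot x'|\le C(D+K)^{1/4}$.*

*Proof.* By (2.4) and (2.5), $|\dot y|\le Cs^{-1/2}\|\nabla v(t)\|_{L^2(\mathsf C_1)}$ as long as $y+\mathsf C_s\subset\mathsf C_1$. Integrating over a time at most $s$ proves (a).

For (b), note that a $2L$-Lipschitz function $g$ on $B'_1$ satisfies $\|g\|_\infty\le C(\|g\|_2^{1/2}+\|g\|_2)$, since $n-1\le2$. As long as $|f|\le L+1$, (2.1) and the trace inequality give the bound on $\partial_tf$. Hence $\|f(t)-f(0)\|_\infty\le CD^{1/4}$. Since $|f(x',0)|\le L$, a continuity argument extends both bounds to all of $I$. The last assertion follows from Poincaré's inequality at $t=0$, the same interpolation, and $f(0,0)=0$. ∎

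## 3. Caccioppoli Inequality

Throughout this section the cylinder is in normal form and centered on $\Gamma$, with $\varrho\le1$ and $D\le\delta_0$.

**Theorem 3.1.** *There are constants $\kappa\in(0,1/16]$, $\Lambda\ge1$ and $\varepsilon_1>0$ such that $\Phi=T+\Lambda^{-1}(D+K)+\Lambda^{-2}P$ satisfies*
$$E+\varrho\le\varepsilon_1\qquad\Longrightarrow\qquad\Phi(\kappa)\le\kappa^2\Phi+C(U+Z).$$

We first estimate the pressure and the energy. No further smallness is needed for this step.

**Lemma 3.2.** *Let $N=D+T+\varrho KD$. For $\kappa\le1/16$,*
$$P(\kappa)\le C\kappa^5P+C_\kappa N, \tag{3.1}$$
$$D(\kappa)+K(\kappa)\le C_\kappa\big(T+U+(P+N)^{1/2}U^{1/8}D^{3/8}\big). \tag{3.2}$$

*Proof.* Let $a$ be optimal for $T$, and let $e=(-a,1)/\sqrt{1+|a|^2}$. Then $|\nu-e|$ is comparable to $|\nabla f-a|$, and $1-\nu\cdot e=\frac12|\nu-e|^2$. The field $e\operatorname{div}X-(e\cdot\nabla)X$ is divergence free, so for compactly supported $X$ it has no flux through $\Gamma_t$. Therefore
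$$\int_{\Gamma_t}\operatorname{div}_\Gamma X=\int_{\Gamma_t}S:\nabla X,\qquad S:\nabla X:=(1-\nu\cdot e)\operatorname{div}X-\nu\cdot((\nu-e)\cdot\nabla)X. \tag{3.3}$$
The momentum equation becomes
$$\varrho\partial_tv+\nabla p=\operatorname{div}G,\qquad G=2\mu\mathbb Dv-\varrho v\otimes v+\sigma S\,\mathcal H^{n-1}\llcorner\Gamma_t .$$

Take $\chi\in C_c^\infty(\mathsf C_1)$ equal to one on $\mathsf C_{3/4}$. We have $|S|\le C|\nu-e|$ and $\|v\otimes v\|_{4/3}\le\|v\|_2\|v\|_4$. Hence
$$\int_I\|\chi G\|^2_{H^{-3/4}}\le CN. \tag{3.4}$$
The same bound holds for $p_0=\Delta^{-1}\operatorname{div}\operatorname{div}(\chi G)$, which is given by a bounded Fourier multiplier. If $\ell$ is optimal for $P$, then $p_1=p-\ell-p_0$ is harmonic in $\mathsf C_{3/4}$, so
$$\int_I\|p_1\|^2_{C^2(\mathsf C_{1/2})}\le C(P+N).$$
Subtract the affine Taylor polynomial of $p_1$ at the moving center of $Q_\kappa$. The rescaled remainder has size $\kappa^3\|p_1\|_{C^2}$, and rescaling time costs a factor $\kappa^{-1}$ in the squared norm. This proves (3.1).

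For (3.2), differentiate $\int_{\Gamma_t}\varphi\,\nu\cdot e=\int_{\{x_n<f\}}e\cdot\nabla\varphi$ using (2.1):
$$\frac d{dt}\int_{\Gamma_t}\varphi\,\nu\cdot e=\int_{\Gamma_t}\big(\partial_t\varphi\;\nu\cdot e+(v\cdot\nu)(e\cdot\nabla\varphi)\big).$$
Subtract $\sigma$ times this identity from (2.3). The surface energy becomes $\frac\sigma2\int_{\Gamma_t}\varphi|\nu-e|^2$, and the surface term on the right becomes
$$\sigma\int_{\Gamma_t}\Big(\tfrac12|\nu-e|^2\partial_t\varphi+(v\cdot\nu)(\nu-e)\cdot\nabla\varphi\Big).$$
Choose $\varphi=\xi^2\theta(t)$, where $\theta$ vanishes near $-1$ and equals one for $t\ge-1/2$. Set
$$\mathcal V^2=\int_I\|v\|^2_{H^{3/4}(\mathsf C_1)}\le CU^{1/4}D^{3/4}.$$

After integration in time, the terms containing $\partial_t\varphi$ are at most $C(U+T)$. The convective term is at most $C\varrho\int_I\|v\|_2\|v\|_4^2\le C(\varrho KD)^{1/2}\mathcal V$. The viscous and capillary fluxes are at most $C(D+T)^{1/2}\mathcal V$. By (2.5),
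$$\langle\ell,v\cdot\nabla\varphi\rangle=-\theta\,\nabla\ell\cdot\int\xi^2v=0,$$
so the pressure term is at most $C(P+N)^{1/2}\mathcal V$.

Korn's inequality for $\xi v$ replaces $\mathbb Dv$ by $\nabla v$, at the cost of $CU$. By Lemma 2.2, $\xi=1$ on $Q_\kappa$ and on the graph of $f$ over $B'_{1/4}$. This proves (3.2). ∎

The tilt $T$ on the right of (3.2) is not of lower order. To control it we test the momentum equation with a divergence free field that is vertical near the interface. In the next two lemmas, unmarked norms are those of $L^2(B'_1\times I)$.

**Lemma 3.3.** *Suppose that $|f-a_0\cdot x'|\le\delta$ on $B'_1\times I$, where $|a_0|\le L$ and $0<\delta\le L+1$. Let $g$ have compact support in $B'_{1/2}\times(-1,\tau)$, with $\nabla g\in L^\infty$, $\partial_tg\in L^2$ and $\int g\,dx'=0$ at each time. Then*
$$\Big|\iint A(\nabla f)\cdot\nabla g\Big|\le CD^{1/2}\big(\delta^{1/2}\|\nabla g\|+C_\delta\|g\|\big)+C_\delta\,\varrho\big(D\|\nabla g\|_\infty+D^{1/2}\|\partial_tg\|\big).$$

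*Proof.* By mollification we may assume that $g$ is smooth. Let $Y$ be a compactly supported solution of $\operatorname{div}'Y=g$ in $B'_{1/2}$. For $n=2$ take the primitive of $g$. For $n=3$ use Bogovskii's operator [8, Section III.3], which is linear, preserves compact support and smoothness, and maps mean-zero functions boundedly from $L^2$ to $H^1_0$ and from $W^{1,4}_0$ to $W^{2,4}_0$.

Let $\chi$ be a smooth function of $(x_n-a_0\cdot x')/\delta$, equal to one on $[-\frac32,\frac32]$ and supported in $(-2,2)$. Set
$$X=g\chi\,e_n-(\partial_n\chi)\,(Y,a_0\cdot Y).$$
Since $(Y,a_0\cdot Y)$ is orthogonal to $(-a_0,1)$, we have $\operatorname{div}X=0$. Near $\Gamma_t$ we have $X=ge_n$, so $\int_{\Gamma_t}\operatorname{div}_\Gamma X=\int A(\nabla f)\cdot\nabla g\,dx'$. Moreover,
$$\|\nabla X\|_{L^2}\le C\delta^{1/2}\|\nabla g\|+C_\delta\|g\|,\qquad\|\nabla X\|_\infty\le C_\delta\|\nabla g\|_\infty,\qquad\|\partial_tX\|_{L^2}\le C_\delta\|\partial_tg\|.$$
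Insert $X$ in (2.2) and use (2.6). ∎

**Lemma 3.4.** *Given $\kappa\le1/16$ and $\gamma>0$, if $D+K+\varrho$ is sufficiently small, then*
$$T(\kappa)\le\gamma(D+K)+C_{\kappa,\gamma}Z .$$

*Proof.* Let $\delta>0$ be small. Let $a_0$ be optimal for $K$, and let $a$ be optimal for $Z$. By Lemma 2.2(b), we may assume that $|f-a_0\cdot x'|\le\delta$.

Take $\zeta\in C_c^\infty(B'_{1/2})$ equal to one on $B'_{1/4}$. Take $\theta\in C_c^\infty(-1,\tau)$ equal to one on $(-1/2,\tau-\delta)$, with $|\theta'|\le C/\delta$. Both take values in $[0,1]$. Define
$$\tilde f=f-a\cdot x'-b(t),\qquad g=\theta\zeta^2\tilde f,\qquad\Theta=\iint\theta\zeta^2|\nabla\tilde f|^2,$$
where $b(t)$ is chosen so that $\int\zeta^2\tilde f\,dx'=0$. Then $\|\tilde f\|^2\le CZ$, and
$$\|\nabla g\|\le\Theta^{1/2}+CZ^{1/2},\qquad\|\nabla g\|_\infty\le C,\qquad\|\partial_tg\|\le CD^{1/2}+C_\delta Z^{1/2}.$$
Since $\iint A(a)\cdot\nabla g=0$, the monotonicity of $A$ gives
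$$c\,\Theta\le\iint A(\nabla f)\cdot\nabla g+C\Theta^{1/2}Z^{1/2}.$$
Lemma 3.3 and Young's inequality yield $\Theta\le C\delta D+C_\delta Z+C_\delta\varrho D$.

We also have $|a-a_0|^2\le C(\Theta+K)$. The remaining times $(\tau-\delta,\tau)$ thus contribute at most $C\delta(\Theta+K)$ to $\iint|\nabla f-a|^2$. Hence
$$T(\kappa)\le C_\kappa\big(\delta(D+K)+C_\delta Z+C_\delta\varrho D\big).$$
Choose $\delta$ small, and then $\varrho$ small. ∎

*Proof of Theorem 3.1.* We may assume that $\varrho K\le1$, so that $N\le2D+T$. Fix $\kappa$ such that the constant in (3.1) satisfies $C\kappa^5\le\kappa^2/2$. For any $\gamma>0$, Lemmas 3.2 and 3.4 and Young's inequality give
$$\Phi(\kappa)\le\tfrac12\kappa^2\Lambda^{-2}P+C_\kappa\Lambda^{-2}(D+T)+C_\kappa\Lambda^{-1}T+\gamma(D+K+P+T)+C_\gamma(U+Z),$$
provided $E+\varrho$ is small in terms of $\gamma$. Choose $\Lambda\ge8C_\kappa\kappa^{-2}$, and then $\gamma=\kappa^2\Lambda^{-2}/4$. ∎

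## 4. Excess Decay

The main result of this section is a regularity criterion that involves only the dissipation.

**Theorem 4.1.** *There is $\delta_*>0$ such that $(x_0,t_0)\in\Gamma$ is regular whenever*
$$\limsup_{r\to0}\ r^{1-n}\iint_{Q_r(x_0,t_0)}|\nabla u|^2<\delta_* .$$

We call a cylinder *backward* if its center is at the final time, so that $I=(-1,0]$. Any center becomes of this type once the solution is restricted to earlier times. The next lemma uses Theorem 5.1, whose proof is independent of this section.

**Lemma 4.2.** *There are $s\in(0,1/16]$ and $\varepsilon_0>0$ such that every backward cylinder centered on $\Gamma$ satisfies*
$$E+\varrho\le\varepsilon_0\qquad\Longrightarrow\qquad E(s)\le s^{2\alpha}E .$$

*Proof.* Let $s=\kappa^j$, with $\kappa$ from Theorem 3.1 and $j$ to be chosen. If no $\varepsilon_0$ works, there is a sequence with $E_k+\varrho_k\to0$ and $E_k(s)>s^{2\alpha}E_k$.

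By Lemma 2.2, $E_k(\kappa^i)\le C_iE_k$. So $E_k>0$, and Theorem 3.1 applies at each radius $\kappa^i$, $i<j$, for large $k$. Pass to the subsequence of Theorem 5.1, and let $\phi_i=\limsup_k\Phi_k(\kappa^i)/E_k$. Then
$$\phi_0\le C,\qquad \phi_{i+1}\le\kappa^2\phi_i+C\kappa^i .$$
Thus $\phi_j\le C\kappa^j$, with $C$ independent of $j$. Since $E\le\Lambda^2\Phi$ and $2\alpha<1$, this is a contradiction when $j$ is large. ∎

The next lemma is what allows an arbitrary slope $L$.

**Lemma 4.3.** *For every $\eta>0$ there are $s\in(0,1/16]$ and $\delta>0$ such that every cylinder centered on $\Gamma$ with $\varrho\le1$ and $D\le\delta$ satisfies $T(s)\le\eta$.*

*Proof.* Consider a sequence with $D_k\to0$, on time intervals $I_k$. By Lemma 2.2(b), along a subsequence $f_k$ converges uniformly to an $L$-Lipschitz function $f_\infty(x')$ that is independent of time. Lemma 3.3, with $a_0=0$ and $\delta=L+1$, gives
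$$\iint A(\nabla f_k)\cdot\nabla g_k\to0 \tag{4.1}$$
for all admissible $g_k$ with $\|\nabla g_k\|_\infty+\|\partial_tg_k\|_{L^2}$ bounded.

Take $g_k=\theta_k(t)\zeta^2(f_k-f_\infty-b_k(t))$. Here $\zeta$ is as in Lemma 3.4, $b_k$ makes the mean zero, and $\theta_k$ is a cutoff equal to one except on intervals of a fixed small length at the ends of $I_k$. Then $g_k\to0$ uniformly, so also $\iint A(\nabla f_\infty)\cdot\nabla g_k\to0$. By monotonicity,
$$\iint\theta_k\zeta^2|\nabla f_k-\nabla f_\infty|^2\to0 .$$
The gradients are bounded and the end intervals are arbitrarily short. Hence $\|\nabla f_k-\nabla f_\infty\|_{L^2(B'_{1/4}\times I_k)}\to0$.

Now (4.1), with $g$ independent of $k$, shows that $\operatorname{div}A(\nabla f_\infty)$ is constant in $B'_{1/4}$. The constant is bounded because $|A|\le1$. Difference quotients of $f_\infty$ solve a uniformly elliptic equation in divergence form. By the De Giorgi–Nash theorem [9, Theorem 8.24], $\|\nabla f_\infty\|_{C^\beta(B'_{1/8})}\le C$, with $\beta>0$ depending only on $n$ and $L$.

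The $s$-paths through the origin tend to zero, by Lemma 2.2(a). So $\limsup_kT_k(s)\le Cs^{2\beta}$. Fix $s$ with $Cs^{2\beta}<\eta$, and the lemma follows by contradiction. ∎

*Proof of Theorem 4.1.* **Step 1: the excess becomes small.** Let $\eta>0$, and take $\delta_*\le\eta$ small enough for Lemma 4.3. For all small $r$, the cylinder $Q_r(x_0,t_0)$ then has $\varrho\le1$, $D\le\eta$ and $T\le\eta$. Thus $N\le2\eta+\eta K$ and $U\le C\eta$.

Fix $\kappa$ such that $C\kappa^5\le1/4$ in (3.1). Lemma 3.2 and Young's inequality give, for small $\eta$,
$$K(\kappa)+P(\kappa)\le\tfrac38P+C\eta K+C\eta\le\tfrac12(K+P)+C\eta .$$
The quantities $K$ and $P$ are finite at the initial radius. Iterating, we find a radius $r$ with $E(r;x_0,t_0)+\rho r\le C\eta$.

**Step 2: decay at nearby points.** Let $(x_1,t_1)\in\Gamma$ be close to $(x_0,t_0)$. By Lemma 2.2(a), $Q_{r/16}(x_1,t_1)\subset Q_r(x_0,t_0)$. The backward cylinder of radius $r/16$ at $(x_1,t_1)$ therefore has $E+\varrho\le C\eta\le\varepsilon_0$, if $\eta$ is small.

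Iterate Lemma 4.2, and use Lemma 2.2(a) for the intermediate radii. The backward cylinders at $(x_1,t_1)$ satisfy $E(r')\le C(r'/r)^{2\alpha}$ for all $r'\le r/16$. The bound on $K$ holds at the time $t_1$ itself, by weak continuity. Hence
$$\min_a\int_{B'_{r'}(x_1')}|\nabla f(\cdot,t_1)-a|^2+\rho\min_c\int_{B_{r'}(x_1)}|u(\cdot,t_1)-c|^2\le C(r')^{n-1}(r'/r)^{2\alpha}.$$
Campanato's criterion gives a uniform $C^\alpha$ bound for $\nabla f(\cdot,t_1)$ near $x_0'$.

Finally, $f$ is Hölder continuous in time, because it is Lipschitz in space and $\partial_tf\in L^2$. Interpolating with the spatial $C^{1,\alpha}$ bound shows that $\nabla f$ is Hölder continuous in time. ∎

## 5. Limiting Equations

It remains to prove the decay of the two weaker quantities.

**Theorem 5.1.** *Consider backward cylinders in normal form, centered on $\Gamma$, with $E_k>0$ and $E_k+\varrho_k\to0$. Along a subsequence, for every $s\in(0,1/16]$,*
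$$\limsup_{k\to\infty}\frac{U_k(s)+Z_k(s)}{E_k}\le Cs,$$
*where $C$ depends neither on $s$ nor on the sequence.*

*Proof.* By Lemma 2.2(a), the $s$-paths through the origin tend uniformly to zero. For $s$ bounded below the claim follows from (2.6), so we only consider small $s$.

**Step 1: the linearized system.** Let $\lambda_k=E_k^{1/2}$. Let $a_k\to a$ be optimal for $K_k$, and let $\ell_k$ be optimal for $P_k$. Test the momentum equation with $\xi^2e_i$. The time derivative drops out by (2.5), and (3.4) gives $\int|\nabla\ell_k|^2dt\le C\lambda_k^2$. Set
$$w_k=\frac{v_k}{\lambda_k},\qquad q_k=\frac{p_k-\ell_k(0,t)}{\lambda_k},\qquad h_k=\frac{f_k-a_k\cdot x'-b_k}{\lambda_k},$$
where the constant $b_k$ makes the mean of $h_k(\cdot,0)$ zero. The following norms are bounded by $C$:
$$\|w_k\|_{L^2H^1},\qquad\|q_k\|_{L^2H^{-1}},\qquad\|h_k\|_{L^\infty H^1},\qquad\|\partial_th_k\|_{L^2L^2}.$$
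Along a subsequence, $w_k\rightharpoonup w$ and $q_k\rightharpoonup q$ weakly, and $h_k\to h$ in $C([-1,0];L^2)$. By Lemma 2.2(b), $f_k\to a\cdot x'$ uniformly.

Let $\Pi=\{x_n=a\cdot x'\}$, with upward unit normal $e$. The traces of $w_k$ on the interface and on $\Pi$ differ in $L^2$ by at most $C\|f_k-a\cdot x'\|_\infty^{1/2}$. Thus (2.1) gives $\partial_th=w\cdot(-a,1)$ on $\Pi$.

Rotate coordinates so that $\Pi=\{y_n=0\}$ and $e=e_n$. From now on regard $h/\sqrt{1+|a|^2}$ as a function on $\Pi$, and call it $h$ again. Then $\partial_th=w_n$ on $\Pi$. Let $\mu_0=\mu^\pm$ on $\{\pm y_n>0\}$, and let $\delta_\Pi$ be the surface measure on $\Pi$. We claim that in $B_1\times(-1,0)$,
$$\varrho_k\partial_tw_k-\operatorname{div}(2\mu_0\mathbb Dw_k)+\nabla q_k=\sigma\Delta'h\;e_n\delta_\Pi+R_k,\qquad R_k\to0\text{ in }L^2_tH^{-4}. \tag{5.1}$$
Since $H^4\subset C^2$, it suffices to test with fields $X$ bounded in $C^2$. There are three errors.

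- The convective stress satisfies $\lambda_k^{-1}\varrho_k\|v_k\otimes v_k\|_{L^2L^1}\le C\lambda_k$, by (2.6).
- The viscosity differs from $\mu_0$ only in a slab of vanishing thickness. So $(\mu-\mu_0)\mathbb Dw_k\to0$ in $L^2L^1$.
- For the capillary term use (3.3), with the reference normal associated with $a_k$, and expand in $\nabla f_k-a_k=\lambda_k\nabla h_k$. After division by $\lambda_k$, the quadratic remainder is $O(\lambda_k)$, uniformly in time. In the linear term, replacing $a_k$ by $a$ and evaluating $\nabla X$ on $\Pi$ costs $o(1)$. After an integration by parts, so does replacing $h_k$ by its limit. The first variation of the normal is $-\nabla'h$, so the linear term converges to $\int_\Pi\nabla'h\cdot\nabla'X_n$, uniformly in $t$ and $X$.

This proves (5.1). In the limit,
$$-\operatorname{div}(2\mu_0\mathbb Dw)+\nabla q=\sigma\Delta'h\;e_n\delta_\Pi,\qquad\operatorname{div}w=0,\qquad\partial_th=w_n|_\Pi. \tag{5.2}$$

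**Step 2: the fractional heat equation.** For a function $g$ on $\Pi$, define $V[g]$ and $\pi[g]$ by their Fourier transforms in $y'$:
$$\hat V_n=\hat g\,(1+|\omega||y_n|)e^{-|\omega||y_n|},\qquad\hat V'=-i\omega\,\hat g\,y_ne^{-|\omega||y_n|},\qquad\hat\pi=\pm2\mu^\pm|\omega|\,\hat g\,e^{-|\omega||y_n|}.$$
The sign in $\hat\pi$ is that of $y_n$. Direct computation gives $\operatorname{div}V=0$, $V_n|_\Pi=g$, $\mathbb DVe_n=0$ on $\Pi$, and
$$-\operatorname{div}(2\mu_0\mathbb DV)+\nabla\pi=2(\mu^++\mu^-)\,|\nabla'|g\;e_n\delta_\Pi,\qquad\|V\|_{H^1(B_1)}+\|\pi\|_{L^2}\le C\|g\|_{H^{1/2}}, \tag{5.3}$$
where $|\nabla'|=(-\Delta')^{1/2}$.

Test (5.2) with $\chi V[g]$, where $\chi\in C_c^\infty(B_1)$. Since $\operatorname{div}(\chi V)=\nabla\chi\cdot V$, we obtain for almost every $t$
$$\Big|\int_\Pi\nabla'h\cdot\nabla'(\chi g)\Big|\le C\big(\|w\|_{H^1}+\|q\|_{H^{-1}}\big)\|g\|_{H^{1/2}} .$$
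Thus $\Delta'h\in L^2H^{-1/2}_{\rm loc}$, and so $h\in L^2H^{3/2}_{\rm loc}$.

Let $c_0=\sigma/(2(\mu^++\mu^-))$. Take $\chi_1\in C_c^\infty(B'_1)$ equal to one on $B'_{3/4}$, and put $g_1=-c_0|\nabla'|(\chi_1h)\in L^2H^{1/2}$. By (5.2) and (5.3), the pair $(w-V[g_1],\,q-\pi[g_1])$ solves the homogeneous stationary system in $B_{3/4}$ at almost every time. Lemma 8.1(a), applied to this stationary solution, bounds all tangential derivatives of its trace on $B'_{1/2}$. The last equation in (5.2) becomes
$$\partial_th+c_0|\nabla'|(\chi_1h)=F\quad\text{in }B'_{1/2}\times(-1,0),\qquad\|F\|_{L^2H^m(B'_{1/2})}\le C_m\ \text{ for all }m .$$

Let $\zeta(y',t)$ be a cutoff supported in $B'_{1/2}$ and vanishing near $t=-1$. Then
$$(\partial_t+c_0|\nabla'|)(\zeta h)=\zeta F+h\,\partial_t\zeta+c_0\big[|\nabla'|,\zeta\big](\chi_1h).$$
The commutator has order zero and a smooth kernel off the diagonal. If $h\in L^2H^m$ near the support of $\zeta$, the right side is therefore in $L^2H^m$. The energy estimate in Fourier variables gives $\zeta h\in L^2H^{m+1}\cap L^\infty H^{m+1/2}$. By induction, on $B'_{1/4}\times(-1/2,0]$,
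$$\|h\|_{L^\infty H^m}+\|\partial_th\|_{L^2H^m}\le C_m\qquad\text{for all }m. \tag{5.4}$$

**Step 3: decay of the height.** By (5.4), the gradient of $h$ oscillates by at most $Cs^{1/2}$ on a cylinder of size $Cs$ at the origin. In the original coordinates, use $a_k+\lambda_k\nabla h(0,0)$ as a competitor for $Z_k(s)$. The strong convergence of $h_k$ gives
$$\limsup_k\frac{Z_k(s)}{E_k}\le Cs^{-n-2}\cdot s^n\cdot s^3=Cs .$$

**Step 4: decay of the velocity.** Take $\chi_2\in C_c^\infty(B'_{1/4})$ equal to one on $B'_{1/8}$, and put $g_2=-c_0|\nabla'|(\chi_2h)$. By (5.4), on $B_1\times(-1/2,0)$ the field $V[g_2]$ is Lipschitz in space, uniformly in time, and $\partial_tV[g_2]\in L^2$.

Set $\tilde w_k=w_k-V[g_2]$ and $\tilde q_k=q_k-\pi[g_2]$. By (5.1) and (5.3), in $B_{1/8}\times(-1/2,0)$,
$$\varrho_k\partial_t\tilde w_k-\operatorname{div}(2\mu_0\mathbb D\tilde w_k)+\nabla\tilde q_k=R_k-\varrho_k\partial_tV[g_2]\to0\quad\text{in }L^2_tH^{-4}.$$
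Let $t_j=-j\varrho_k/128$. Each window $B_{1/8}\times(t_j-\varrho_k/64,t_j)$ rescales to the setting of Lemma 8.1(b). Every term of that estimate is a time integral of a squared norm, so its constants do not depend on $\varrho_k$.

The later halves of the windows tile the time axis, and the full windows overlap at most twice. Summing over $j$, and adding back $V[g_2]$, we find
$$\limsup_k\int_{-1/4}^0\min_c\int_{B_s}|w_k-c|^2\le Cs^{n+2}\qquad\text{for }s\le\tfrac1{16}.$$
For large $k$, the moving cylinder of radius $s$ lies in $B_{Cs}\times(-s,0]$. Hence $\limsup_kU_k(s)/E_k\le Cs^{-n-1}s^{n+2}=Cs$. ∎

## 6. The Singular Set

*Proof of Theorem 1.1.* Let $\Sigma$ be the set of points of $\Gamma$ that are not regular. It is relatively closed, and (1) holds by definition. To prove (2), we may replace $\Sigma$ by its intersection with a compact subset of $\Omega\times(0,t_*]$.

By Lemma 2.2(a) and Theorem 4.1, there is $\delta_1\in(0,\delta_0]$ with the following property. If $(x,t)\in\Sigma$ and $r_0$ is small, then $D(16^{-j}r_0;x,t)>\delta_1$ for some $j\ge0$. Let $\Sigma'$ be the set of points where the first such index is $j=0$, and let $\Sigma''=\Sigma\setminus\Sigma'$.

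For $m\ge1$, set
$$d_m=|\nabla u|^2\,\mathbf 1_{\{|\nabla u|>m\}},\qquad\varepsilon_m=\iint d_m\ \longrightarrow\ 0\quad(m\to\infty).$$
We choose $r_0$ small in terms of $m$. The set $\{|\nabla u|\le m\}$ contributes at most $Cm^2r^2$ to $D(r)$. So for $r\le16r_0$,
$$D(r;x,t)>16^{1-n}\delta_1\qquad\Longrightarrow\qquad\iint_{Q_r(x,t)}d_m\ge c\,r^{n-1}. \tag{6.1}$$

**Covering $\Sigma''$.** Each $(x,t)\in\Sigma''$ has a radius $r=16^{-j}r_0$, $j\ge1$, with
$$D(r;x,t)>\delta_1\ge D(16r;x,t).$$
Select a maximal disjoint family $Q_{r_i}(x_i,t_i)$ among these cylinders, treating the radii in decreasing order. By (6.1),
$$\sum_ir_i^{n-1}\le C\varepsilon_m .$$
The cylinder of any $(x,t)\in\Sigma''$ meets a selected one with $r_i\ge r$. Put $Q_{16r_i}(x_i,t_i)$ in normal form; Lemma 2.2(a) applies to it. The path of the selected cylinder stays within $1/32$ of the origin. At a time when the two cylinders meet, the path through $(x,t)$ is therefore in $\mathsf C_{1/4}$. By the same lemma, it moves by at most $1/32$ between that time and $t$. Hence $(x,t)\in Q_{16r_i}(x_i,t_i)$.

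The cylinder $Q_{16r_i}(x_i,t_i)$ lasts a time at most $32r_i$, and its slices have diameter at most $Cr_i$. In terms of Hausdorff content, and with upper integrals,
$$\mathcal H^{n-1}_\infty(\Sigma''_t)\le C\varepsilon_m\ \text{ for every }t,\qquad\int^*\mathcal H^{n-2}_\infty(\Sigma''_t)\,dt\le C\varepsilon_m. \tag{6.2}$$

**Covering $\Sigma'$.** Let $R=16r_0$, fix $t$, and let $\mathcal O$ be the $r_0$-neighborhood of $\Sigma'_t$. Every $\tilde x\in\mathcal O$ satisfies $D(R;\tilde x,t)>16^{1-n}\delta_1$. Otherwise Lemma 2.2(a) would give $Q_{r_0}(x,t)\subset Q_R(\tilde x,t)$ for a nearby $x\in\Sigma'_t$, and then $D(r_0;x,t)\le\delta_1$.

Integrate (6.1) over $\tilde x\in\mathcal O$. Since the flow of $R$-paths preserves volume,
$$c\,R^{n-1}|\mathcal O|\le|\mathsf C_R|\int_{I_R(t)}\int_\Omega d_m .$$
So $\Sigma'_t$ is covered by at most $CR^{1-n}\int_{I_R(t)}\int_\Omega d_m$ balls of radius $R$. This gives (6.2) for $\Sigma'$ as well, the second bound by Fubini's theorem.

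Adding the two estimates and letting $m\to\infty$ proves (2). ∎

## 7. Further results

For smooth periodic solutions, the slope bound is the only assumption that needs to be checked.

**Corollary 7.1.** *Let $(u,p,\Gamma_t)$ be a smooth solution of (1.1) on $\mathbb T^n\times[0,t_*)$, where $n\in\{2,3\}$ and $t_*<\infty$. Suppose that, for $t$ close to $t_*$, the interface is a uniformly Lipschitz graph in a box $\Omega$ and stays away from the top and bottom of the box. Then $\Gamma_t\cap\Omega$ converges to a Lipschitz graph $\Gamma_{t_*}$. Outside a relatively closed subset of $\Gamma_{t_*}$ of zero $\mathcal H^{n-1}$ measure, the interfaces are locally bounded in $C^{1,\alpha}$ up to time $t_*$, for any given $\alpha<1/2$.*

*Proof.* The energy identity and Korn's inequality bound $u$ in $L^\infty L^2\cap L^2H^1$, and they bound the area of $\Gamma_t$. By (2.1), $\partial_tf\in L^2$, so $f$ extends continuously to $t_*$. Up to a function of time,
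$$p=\Delta^{-1}\operatorname{div}\operatorname{div}\big(2\mu\mathbb Du-\rho u\otimes u+\sigma(\mathrm{Id}-\nu\otimes\nu)\,\mathcal H^{n-1}\llcorner\Gamma_t\big).$$
Split the tensor with a cutoff supported in $\Omega$. The inner part is in $L^2_tH^{-3/4}$, as in (3.4). The outer part is a measure whose mass is in $L^2_t$, and its contribution to $p$ is smooth in a smaller box. Thus $p\in L^2_tH^{-1}_{\rm loc}$, and Theorem 1.1 applies. ∎

**Remark 7.2.** The theorem fails if the graph hypothesis is simply dropped. Let one fluid occupy the half-space $\{x_n<0\}$ together with disjoint closed balls $\overline B_{r_i}(x_i)\subset\{x_n>0\}$. Choose $r_i\le2^{-i}$, with the balls accumulating at every point of a disc in $\{x_n=0\}$. Take
$$u=0,\qquad p=\sum_i\frac{(n-1)\sigma}{r_i}\,\mathbf 1_{B_{r_i}(x_i)} .$$
This is a stationary solution of (2.2) and (2.3), with locally finite energy and no dissipation. The interface is not a graph near any point of the disc.

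## 8. Appendix

We prove the estimates used in Section 5 for the Stokes system with a flat viscosity jump. Recall that $\mu_0=\mu^\pm$ on $\{\pm y_n>0\}$.

**Lemma 8.1.** *Suppose that in $B_1\times(-1,0)$,*
$$\partial_tw-\operatorname{div}(2\mu_0\mathbb Dw)+\nabla q=R,\qquad\operatorname{div}w=0,$$
*and let $\mathcal N^2=\|w\|^2_{L^2H^1}+\|q\|^2_{L^2H^{-1}}$.*

(a) *If $R=0$, then for every $m$, $\nabla'^mw$ is bounded in $L^2H^1$ by $C_m\mathcal N$ on every smaller backward cylinder, with a constant that also depends on that cylinder. Moreover,*
$$\int_{-1/2}^0\int_{B_s}|\nabla w|^2\le Cs^n\mathcal N^2\qquad\text{for }s\le\tfrac12 .$$

(b) *For general $R$ and $s\le1/2$,*
$$\int_{-1/2}^0\min_c\int_{B_s}|w-c|^2\le Cs^{n+2}\mathcal N^2+C_s\|R\|^2_{L^2H^{-4}},$$
*where $C$ is independent of $s$.*

*Proof.* (a) We have $\Delta q=\operatorname{div}\operatorname{div}(2\mu_0\mathbb Dw)$. Splitting off a harmonic part as in Lemma 3.2 shows that $q$ is locally bounded in $L^2L^2$ by $C\mathcal N$. Then $\partial_tw\in L^2H^{-1}_{\rm loc}$, which justifies energy estimates.

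A tangential difference quotient $(w^h,q^h)$ solves the same system. Test it with $\varphi^2w^h$, where $\varphi$ is a cutoff vanishing near the lateral boundary and the initial time. Moving the difference quotient off the pressure gives, with local $L^2$ norms,
$$\Big|\iint q^h\,w^h\cdot\nabla\varphi^2\Big|\le C\|q\|\big(\|\varphi\nabla w^h\|+\|w^h\|\big).$$
Korn's inequality now yields $\|\varphi\nabla w^h\|\le C\mathcal N$. Thus $(\nabla'w,\nabla'q)$ is a solution in the same class on a smaller cylinder. By induction, $\nabla'^mw\in L^2H^1$ and $\nabla'^mq\in L^2L^2$ locally, for all $m$.

It follows that $\nabla'w$ and $\partial_nw_n=-\operatorname{div}'w'$ are locally bounded in $L^\infty_yL^2_t$. It remains to prove the same for $\partial_nw_j$, $j<n$. Let $W=\varphi w_j$ and $\mathsf H=H^2(\mathbb R^{n-1})$. The $j$-th equation gives
$$(\partial_t+1)W-\partial_n(\mu_0\partial_nW)=F+g\,\delta_\Pi\qquad\text{for }t<0 .$$
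Here $F\in L^2_{t,y_n}(\mathsf H)$ collects the tangential, pressure and cutoff terms. The function $g\in L^2_t(\mathsf H)$ comes from the jump of $\mu_0$ multiplying the traces of $\partial_jw_n$ and $w_j$. Both have norm at most $C\mathcal N$.

Extend $F$ and $g$ by zero for $t>0$ and solve on the whole time axis. By uniqueness, the solution agrees with $W$ for $t<0$. Take the Fourier transform in time, with variable $\lambda$, and put $\beta=(1+i\lambda)^{1/2}$ with $\operatorname{Re}\beta>0$. Then
$$\hat W=\frac{\hat g\,e^{-\beta|y_n|/\sqrt{\mu_0}}}{\beta(\sqrt{\mu^+}+\sqrt{\mu^-})}+W_2,\qquad\beta^2W_2-\partial_n(\mu_0\partial_nW_2)=\hat F .$$
The normal derivative of the first term is bounded in $\mathsf H$ by $C\|\hat g\|_{\mathsf H}$. Testing the second equation with $\overline{W_2}$ gives $|\beta|^2\|W_2\|+\|\partial_nW_2\|\le C\|\hat F\|$ in $L^2_{y_n}(\mathsf H)$. The equation then bounds $\mu_0\partial_nW_2$ in $H^1_{y_n}(\mathsf H)$, and hence in $L^\infty_{y_n}(\mathsf H)$.

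Plancherel's theorem and the embedding $\mathsf H\subset L^\infty$ give $\|\partial_nW\|_{L^\infty_yL^2_t}\le C\mathcal N$. This proves (a).

(b) By (a) and Poincaré's inequality, the left side is at most $C_0s^{n+2}\mathcal N^2$ when $R=0$. Take $C=2C_0$ and fix $s$. If no $C_s$ works, there is a sequence with $\mathcal N_k=1$ and $R_k\to0$ in $L^2H^{-4}$, whose left sides exceed $2C_0s^{n+2}$.

The derivatives $\partial_tw_k$ are bounded in $L^2H^{-4}$. By the Aubin–Lions lemma, a subsequence of $w_k$ converges strongly in $L^2$. The limit solves the system with $R=0$ and $\mathcal N\le1$, which is a contradiction. ∎
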